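\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Problem}[Theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

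\begin{document}

\title[Absolute continuity of the IDS for all frequencies]{Absolute continuity of the integrated density of states in the supercritical regime for all irrational frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the integrated density of states (IDS) of a one-frequency Schr\"odinger operator with analytic potential is absolutely continuous wherever the Lyapunov exponent is positive, for every irrational frequency. This was known when $\beta(\alpha)=0$ or when the acceleration is one. For Diophantine frequencies we obtain the same conclusion for analytic potentials on $\T^d$ and for large, nowhere flat Gevrey potentials on $\T$ and $\T^2$. For one Diophantine frequency and an analytic potential we also determine, up to the endpoint, the $L^p$ spaces containing the density. The proof follows the distribution of the slopes of finite-volume eigenvalues from scale to scale. It uses neither localization nor Aubry duality.
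\end{abstract}

\maketitle

\section{Introduction}

\subsection{Schr\"odinger operators with one frequency}
We study the operators
\begin{equation}\label{op}
(H(x)u)_j=u_{j+1}+u_{j-1}+V(x+j\alpha)u_j,\qquad x\in\T^d,
\end{equation}
on $\ell^2(\Z)$, where $V$ is real valued and $(1,\alpha)$ is rationally independent. The density of states measure $\nu$ is the average over $x$ of the spectral measure of $H(x)$ at the origin, and the IDS is $\cN(E)=\nu((-\infty,E])$. Let $L(E)$ be the Lyapunov exponent. Call $\alpha$ \emph{Diophantine} if $\dist(k\cdot\alpha,\Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$. For $d=1$, let $p_k/q_k$ be the convergents of $\alpha$ and put $\beta(\alpha)=\limsup q_k^{-1}\log q_{k+1}$.

Where $L>0$ the individual spectral measures are singular for almost every $x$, and it is not clear that averaging over a finite-dimensional torus makes them absolutely continuous. Eliasson, who had proved pure point spectrum at large coupling \cite{Eli}, raised the following question.

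\begin{Problem}[{\cite[Problem 4.2.1]{MY}}]\label{prob}
For $d=1$, a Diophantine frequency and a large potential, is $\cN$ absolutely continuous or singular continuous?
\end{Problem}

Our main result needs no condition on the frequency or on the size of the potential.

\begin{Theorem}\label{main}
Let $V\in C^\omega(\T,\R)$ and let $\alpha$ be any irrational number. Then the restriction of $\nu$ to $\{E:L(E)>0\}$ is absolutely continuous.
\end{Theorem}

In particular, by \cite{SS}, for each nonconstant analytic $W$ there is $\lambda_0(W)$ such that the IDS of $V=\lambda W$ is absolutely continuous for all $|\lambda|>\lambda_0$ and all irrational $\alpha$.

Earlier results restrict either the frequency or the potential. Goldstein and Schlag \cite{GS2} treated almost every frequency. For a fixed Diophantine frequency and large coupling, Wang, Xu, You and Zhou \cite{WXYZ} answered Problem \ref{prob} for trigonometric polynomials, and Li, Wang, You and Zhou \cite{LWYZ} for analytic potentials. Ge and Jitomirskaya \cite[Theorem 1.4]{GJ2} recently proved Theorem \ref{main} under the assumption $\beta(\alpha)=0$.

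All irrational frequencies were covered by Avila and Damanik \cite{AD} for the noncritical almost Mathieu operator, and by Ge and Jitomirskaya \cite{GJ1} for noncritical Type I operators; see also \cite{GJZ}. In the supercritical regime, Type I means that Avila's acceleration \cite{A0} equals one. Thus the new case in Theorem \ref{main} is $\beta(\alpha)>0$ with arbitrary acceleration. For such frequencies $H(x)$ may have no eigenvalues, and $\cN$ need not be H\"older continuous \cite{ALSZ}.

An energy in the spectrum with $L(E)=0$ is \emph{subcritical} if the exponent still vanishes after small imaginary shifts of the phase, and \emph{critical} otherwise. Combined with Avila's work on almost reducibility \cite{A1,A2}, Theorem \ref{main} identifies the singular part of $\nu$.

\begin{Corollary}\label{crit}
For $V\in C^\omega(\T,\R)$ and any irrational $\alpha$, the singular part of $\nu$ is the restriction of $\nu$ to the critical energies.
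\end{Corollary}

For each irrational $\alpha$, a typical analytic potential has no critical energies \cite{A0}. Its IDS is therefore absolutely continuous.

\subsection{Several frequencies and Gevrey potentials}
The method does not depend on the dimension of the torus, and it uses little of the analyticity. A smooth function is \emph{Gevrey} if its Fourier coefficients are $O(e^{-|k|^c})$ for some $c>0$. It is \emph{nowhere flat} if at each point some derivative of positive order is nonzero.

\begin{Theorem}\label{multi}
Let $\alpha\in\R^d$ be Diophantine.
\begin{enumerate}
\item For any $d$ and any $V\in C^\omega(\T^d,\R)$, the measure $\nu$ is absolutely continuous on $\{L>0\}$.
\item If $d\le2$ and $W$ is Gevrey and nowhere flat, then the IDS of $V=\lambda W$ is absolutely continuous for $|\lambda|>\lambda_0(W,\alpha)$.
\end{enumerate}
\end{Theorem}

Part (2) settles Problem \ref{prob} for the Gevrey potentials of \cite{Eli}. We know of no earlier result of type (1) for $d\ge2$. The multi-frequency theorems of \cite{WXYZ,LWYZ} concern a different model, with lattice $\Z^d$ and phase in $\T$, which we do not treat. We have not been able to remove the Diophantine condition when $d\ge2$.

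\subsection{Integrability of the density}
If $\cN'\in L^p$, then $\cN$ is H\"older continuous with exponent $1-1/p$. For one Diophantine frequency the converse holds up to the endpoint.

\begin{Theorem}\label{Lp}
Let $V\in C^\omega(\T,\R)$, let $\alpha$ be Diophantine, and let $L>0$ on a compact interval $I$. If $\cN$ is H\"older continuous on $I$ with exponent $\varrho\in(0,1)$, then $\cN'$ is locally in $L^p$ in the interior of $I$ for every $1\le p<1/(1-\varrho)$.
\end{Theorem}

Han and Schlag \cite{HS} proved H\"older continuity with any exponent below $1/(2\kappa)$ near a supercritical energy of acceleration $\kappa\ge1$; see \cite{YY} on the sharpness of this exponent. Hence $\cN'\in L^p$ near such an energy for each $p<2\kappa/(2\kappa-1)$.

\subsection{Ideas of the proof}
Let $E_i(x)$ be the eigenvalues of a box of length $n$. Those with slope at least $\sigma$ contribute a density at most $C\sigma^{-2}$ to the finite-volume density of states. So it is enough to show that most slopes stay away from zero as $n\to\infty$.

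At a suitable initial scale, comparable to $q_k^2$, most slopes exceed $e^{-\epsilon q_k}$. The exclusion of small slopes by a Sard-type argument is due to Goldstein and Schlag \cite{GS2}, and was used at a fixed frequency by Han, Schlag and Yang \cite{HSY}. Our version for $\T^d$ uses Yomdin's argument \cite{Y}.

The main task is to carry this bound to all larger scales without following individual eigenvalues. When boxes are joined, the distribution of slopes changes appreciably only if $\partial_xH$ couples eigenvalues that are very close. Lemma \ref{pairs} bounds the total coupling by the square root of the measure of a small neighbourhood of the spectrum. The bound involves neither the length of the box nor the eigenvalue spacing. If $q_{k+1}$ is huge, then even a box of length nearly $q_{k+1}$ has its spectrum in an exponentially small set. We can therefore cross the whole range between $e^{aq_k}$ and $q_{k+1}$ in a bounded number of steps, at a cost $e^{-cq_k}$ that does not depend on $q_{k+1}$.

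\section{Preliminaries}

From now on $V$ is Gevrey (this includes analytic potentials), and $I$ is a compact interval on which $L$ is continuous and $L\ge\gamma>0$. We write $\E$ for integration over $x\in\T^d$ and $\be_j$ for the standard basis vectors. Constants may depend on $V,\alpha,I$, and on $\epsilon$ when it is present.

\subsection{Finite boxes}
For a finite interval $\Lambda\subset\Z$ let $H_\Lambda(x)$ be the restriction of $H(x)$ to $\Lambda$, and put
\[
G_\Lambda(x,z)=(H_\Lambda(x)-z)^{-1},\qquad f_\Lambda(x,z)=\det(z-H_\Lambda(x)),\qquad f_\emptyset=1.
\]
The subscript $n$ stands for $\Lambda=[0,n-1]$. Cramer's rule gives
\begin{equation}\label{cramer}
|G_{[a,b]}(j,k)|=|f_{[a,j-1]}f_{[k+1,b]}|\,/\,|f_{[a,b]}|,\qquad a\le j\le k\le b.
\end{equation}

The eigenvalues $E_1(x)<\dots<E_n(x)$ of $H_n(x)$ are simple, hence smooth functions on $\T^d$. Let $\psi_i$ be real normalized eigenvectors. The measures $\nu_n=\frac1n\E\sum_i\delta_{E_i}$ converge weakly to $\nu$, and $\nu$ has no atoms. Moreover
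\begin{equation}\label{gap}
E_{i+1}-E_i\ge e^{-Cn}.
\end{equation}
Indeed, the solution $u(E)$ with $u_{-1}=0$, $u_0=1$ satisfies $\|\partial_Eu\|\le e^{Cn}$ on $[0,n-1]$, while $u(E_i)$ and $u(E_{i+1})$ are orthogonal there and have norm at least one.

\subsection{Transfer matrices and large deviations}
The transfer matrix is
\begin{equation}\label{transfer}
A_n(x,E)=\prod_{j=n-1}^{0}\begin{pmatrix}E-V(x+j\alpha)&-1\\1&0\end{pmatrix}
=\begin{pmatrix}f_{[0,n-1]}&-f_{[1,n-1]}\\ f_{[0,n-2]}&-f_{[1,n-2]}\end{pmatrix},
\end{equation}
and $L(E)=\inf_n\frac1n\E\log\|A_n\|$. We write $A_n^\omega$ and $L(\omega,E)$ when $\alpha$ is replaced by $\omega$. For every $\epsilon>0$,
\begin{equation}\label{upper}
\|A^\omega_n(x,E)\|\le Ce^{n(L(E)+\epsilon)}\qquad\text{for all $n$, $x$, all $E\in I$, and all $\omega$ near $\alpha$}.
\end{equation}
To see this, fix $E_0\in I$. By \cite{F} there is $m$ with $\sup_x\|A_m(x,E_0)\|<e^{m(L(E_0)+\epsilon)}$. This strict inequality persists for $(\omega,E)$ near $(\alpha,E_0)$, and submultiplicativity and compactness give \eqref{upper}.

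We only need lower deviations, measured by
\[
\cD(\ell,\epsilon)=\sup_{E\in I}\ \mes\{x:\|A_\ell(x,E)\|<e^{\ell(L(E)-\epsilon)}\}.
\]

\begin{Theorem}[{Bourgain--Jitomirskaya \cite[Theorem 1 and Lemma 4]{BJ}}]\label{BJ}
Let $V\in C^\omega(\T,\R)$ and let $\alpha$ be irrational.
\begin{enumerate}
\item $L(\omega,E)$ is jointly continuous at $(\alpha,E)$ for every $E$.
\item For each $\epsilon>0$ there are an integer $C_0$ and $c>0$ such that $\cD(\ell,\epsilon)\le e^{-cq_k}$ whenever $k$ is large and $\ell\ge C_0q_k$.
\end{enumerate}
\end{Theorem}

We say that \emph{(LD) holds on $I$} if for every $\epsilon>0$ there is $c>0$ with $\cD(\ell,\epsilon)\le e^{-\ell^c}$ for all large $\ell$.

\begin{Theorem}\label{LD}
Let $\alpha$ be Diophantine.
\begin{enumerate}
\item \emph{(\cite{BG,GS1}, \cite[Chapter 5]{B1}, \cite{B2})} If $V\in C^\omega(\T^d,\R)$, then $L$ is continuous and (LD) holds on compact intervals.
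\item \emph{(Klein \cite[Theorem 1.1 and Section 6]{K})} Let $d=2$ and $V=\lambda W$, where $W$ is Gevrey and nowhere flat and $|\lambda|>\lambda_0(W,\alpha)$. Then, on a compact interval containing the spectrum, $L$ is continuous and positive and (LD) holds.
\end{enumerate}
\end{Theorem}

\subsection{Semi-algebraic sets}\label{sa}
We use the following facts; see \cite{BPR} or \cite[Chapter 9]{B1}. A set defined by a first-order formula of bounded length in real polynomials of degree at most $D\ge2$ is semi-algebraic and has at most $D^C$ connected components. The exponent $C$ does not depend on the coefficients. A semi-algebraic function of one variable is $C^1$ off a finite set.

Truncate the Fourier series of $V$, and then the Taylor series of the exponentials. This replaces the diagonal entries of $H_n(x)$ by real polynomials in $x$ of degree at most $n^C$, and gives a Jacobi matrix $\tilde H(x)$ with
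\begin{equation}\label{poly}
\|H_n-\tilde H\|_{C^1([0,1]^d)}\le e^{-n^2}.
\end{equation}
Tildes will mark its eigenvalues and eigenvectors. The polynomial $p(x,E)=\det(E-\tilde H(x))$ has degree at most $n^C$, and $\partial_Ep\neq0$ at its real zeros.

\section{Preparation lemmas}

Fix a unit vector $\bv\in\R^d$ and let a prime on a function of $x$ denote $\bv\cdot\nabla_x$. All estimates are uniform in $\bv$. The matrix $B=H_n'$ is diagonal and bounded uniformly in $n$. We put $B_{ij}=\langle\psi_i,B\psi_j\rangle$, so that $E_i'=B_{ii}$. With the cutoff $\chi(E)=\min\{1,\dist(E,\R\setminus I)\}$, define
\begin{align*}
F_n(\sigma)&=\frac1n\,\E\,\#\{i:\chi(E_i)|E_i'|>\sigma\},\\
s(n,\delta)&=\E\,\mes\bigcup_{E_i\in I}[E_i-\delta,E_i+\delta].
\end{align*}
Trivially $s(n,\delta)\le2n\delta$.

\subsection{Sum rules}
Second-order perturbation theory gives, for any real weights $g_i$,
\begin{equation}\label{sum}
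\sum_ig_iE_i''=\sum_ig_i\langle\psi_i,H_n''\psi_i\rangle+\sum_{i\ne j}\frac{g_i-g_j}{E_i-E_j}B_{ij}^2 .
\end{equation}
We use this classical identity twice. The first use is in the spirit of the Bouleau--Hirsch criterion for absolute continuity \cite{BH}.

\begin{Lemma}\label{criterion}
For every $\sigma>0$, the absolutely continuous part of $\nu$ satisfies
\[
\nu_{ac}(I)\ge\limsup_{n\to\infty}F_n(\sigma).
\]
\end{Lemma}

\begin{proof}
Let $\phi\ge0$ be continuous with compact support, and let $g(E)=\int_{-\infty}^E\phi$. Take $g_i=g(E_i)$ in \eqref{sum}. The last sum is nonnegative, so integration by parts on $\T^d$ gives
\[
\E\sum_i\phi(E_i)|E_i'|^2=-\E\sum_ig(E_i)E_i''\le Cn\int\phi .
\]
Hence the part of $\nu_n$ coming from eigenvalues with $\chi(E_i)|E_i'|>\sigma$ has density at most $C\sigma^{-2}$. It is supported in $I$ and has mass $F_n(\sigma)$. Every weak limit point of these measures is absolutely continuous, supported in $I$, and bounded above by $\nu$.
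\end{proof}

\begin{Lemma}\label{pairs}
For all $n$ and $\delta>0$,
\[
\frac1n\,\E\sum_{\substack{i\ne j,\ E_i\in I\\ |E_i-E_j|\le\delta}}B_{ij}^2\le C\,s(n,\delta)^{1/2}.
\]
\end{Lemma}

\begin{proof}
Take $g_i=i$ in \eqref{sum} and integrate. Since $\E E_i''=0$, we get
\begin{equation}\label{rank}
\E\sum_{i\ne j}\frac{|i-j|}{|E_i-E_j|}B_{ij}^2\le Cn^2 .
\end{equation}
Let $K>0$. Call a pair $(i,j)$ in the sum of the lemma \emph{sparse} if $|i-j|\le Kn|E_i-E_j|$. By \eqref{rank}, the pairs that are not sparse contribute at most $C/K$.

Fix $x$, and attach to each sparse pair the closed real interval with endpoints $i,j$. By Vitali's lemma there is a disjoint subfamily whose concentric triples cover all these intervals. The triple of an interval of integer length $r\ge1$ contains at most $4r$ integers. The energy intervals with endpoints $E_i,E_j$ that correspond to the subfamily are also disjoint, and they lie in
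\[
U(x)=\bigcup_{E_i\in I}[E_i-\delta,E_i+\delta].
\]
So at most $4Kn\mes U(x)$ indices $i$ occur in sparse pairs. For each $i$ we have $\sum_jB_{ij}^2\le\|B\|^2$. Thus the sparse pairs contribute at most $CKs(n,\delta)$. Optimizing in $K$ proves the lemma.
\end{proof}

\subsection{Barriers}
In the iteration, positivity of $L$ enters only through the following notion.

\begin{Definition}
A pair $(R,w)$, with $R$ a positive integer and $w>0$, is a \emph{barrier} if
\[
\mes\{(x,E)\in\T^d\times I:|f_R(x,E)|<1/w\}\le w.
\]
\end{Definition}

A barrier remains one when $w$ is increased.

\begin{Lemma}\label{barrier}
For large $R$, the pair $\bigl(R,\ |I|\,\cD(R,\gamma/2)+e^{-\gamma R/10}\bigr)$ is a barrier.
\end{Lemma}

\begin{proof}
Divide the four entries in \eqref{transfer} by $f_R$. Up to sign we obtain $1$, two diagonal entries of $G_R$, and, by Jacobi's identity, a $2\times2$ minor of $G_R$. Hence $\|A_R\|\le|f_R|(1+\|G_R\|)^2$.

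Outside a set of $(x,E)$ of measure $|I|\cD(R,\gamma/2)$ we have $\|A_R\|\ge e^{\gamma R/2}$. Outside a set of measure $2Re^{-\gamma R/8}$ we have $\|G_R\|\le e^{\gamma R/8}$. When both hold, $|f_R|\ge\frac14e^{\gamma R/4}$.
\end{proof}

\subsection{Slopes at an initial scale}
For $d=1$ and analytic $V$, the next lemma is essentially contained in \cite[Section 3]{HSY}; see also \cite{GS2}.

\begin{Lemma}\label{sard}
For large $n$ and $e^{-n}\le\sigma\le1$, the set
\[
\{E_i(x):1\le i\le n,\ x\in\T^d,\ |\nabla E_i(x)|\le\sigma\}
\]
can be covered by $n^C$ intervals of length $\sigma$.
\end{Lemma}

\begin{proof}
By \eqref{gap} and \eqref{poly}, the eigenprojections of $H_n$ and $\tilde H$ differ by at most $e^{-n^2+Cn}$. Thus $|E_i-\tilde E_i|\le\sigma$ and $|\nabla E_i-\nabla\tilde E_i|\le\sigma$. It suffices to cover the projection $Y$ to the $E$-axis of the compact set
\[
Z=\{(x,E)\in[0,1]^d\times\R:\ p=0,\ |\nabla_xp|^2\le4\sigma^2(\partial_Ep)^2\}.
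\]
Since $Y$ has at most $n^C$ components, we only need $\mes Y\le n^C\sigma$.

For $E\in Y$ let $\xi(E)$ be the lexicographically least $x$ with $(x,E)\in Z$. The graph of $\xi$ is defined by a formula of bounded length. For each coordinate $\xi_k$ and all but finitely many $y$, the set $\{\xi_k=y\}$ is finite, and so has at most $n^C$ points. Therefore $\int_Y|d\xi_k/dE|\,dE\le n^C$.

On an interval where $\xi$ is $C^1$ we have $E=\tilde E_i(\xi(E))$ for a fixed $i$. Differentiation gives $1\le2\sigma\sum_k|d\xi_k/dE|$. Now integrate over $Y$.
\end{proof}

\begin{Proposition}\label{initial}
Fix $0<\epsilon\le\gamma/20$ and $b\ge2$. Let $\ell\to\infty$ along a sequence on which $\cD(\ell,\epsilon)=O(\ell^{-A})$ for every $A$. Let $n$ be the largest power of two not exceeding $\ell^{b}$. Then one can choose $\bv=\bv(\ell)$ so that
\[
F_n(e^{-5\epsilon\ell})\ge\nu(I)-o(1).
\]
\end{Proposition}

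\begin{proof}
Let $E\in I$ and $\ell\le j<n-\ell$. By \eqref{transfer}, outside a set of $x$ of measure $\cD(\ell,\epsilon)$ there is an interval $\Lambda$ of length at most $\ell$, with endpoints within distance $2$ of $j\pm\ell/2$, such that $|f_\Lambda(x,E)|\ge\frac12e^{\ell(L(E)-\epsilon)}$. By \eqref{cramer} and \eqref{upper},
\[
|G_\Lambda(j,k)|\le Ce^{2\epsilon\ell-\gamma|j-k|}.
\]
So the vector $\phi=G_\Lambda(x,E)\be_j$, extended by zero, satisfies
\[
\|\phi\|\le e^{3\epsilon\ell},\qquad\|(H_n-E)\phi-\be_j\|\le e^{-\gamma\ell/4}.
\]
Put $\sigma=e^{-4\epsilon\ell}$ and $J=[E-\sigma,E+\sigma]$. Applying the projection $1_J(H_n)$, we get $\|1_J(H_n)\be_j\|\le\sigma\|\phi\|+e^{-\gamma\ell/4}\le2e^{-\epsilon\ell}$. Hence
\[
\E\|1_J(H_n)\be_j\|^2\le\cD(\ell,\epsilon)+4e^{-2\epsilon\ell}.
\]

By Lemma \ref{sard}, the eigenvalues in $I$ with $|\nabla E_i|\le\sigma$ lie in a union $S$ of $n^C$ such intervals $J$, independent of $x$. Write $\nu_n(S)=\frac1n\sum_j\E\|1_S(H_n)\be_j\|^2$ and bound the $2\ell$ terms near the boundary by one. This gives
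\[
\nu_n(S)\le2\ell/n+n^C\bigl(\cD(\ell,\epsilon)+4e^{-2\epsilon\ell}\bigr)=o(1).
\]
Since $\nu_n\to\nu$ and $\nu$ has no atoms, $\nu_n(\{\chi>e^{-\epsilon\ell/2}\})\ge\nu(I)-o(1)$. Finally, for a fixed nonzero vector $u$ and a uniformly random $\bv$, the probability that $|\bv\cdot u|\le e^{-\epsilon\ell/2}|u|$ is $o(1)$. Averaging over $\bv$ proves the claim.
\end{proof}

\section{Key iteration step}

\begin{Proposition}\label{step}
Let $(R,w)$ be a barrier, let $n>2R$, and let $m$ be a multiple of $n$. Suppose that $0<\theta<1$ and $\delta>0$ satisfy
\begin{equation}\label{hyp}
\max\Bigl\{\delta,\ \frac{w}{n\delta},\ s(n,\delta),\ s(m,\delta)\Bigr\}\le\theta^6 .
\end{equation}
Then for all $\sigma>0$,
\[
F_m(\sigma)\ge F_n(\sigma+\theta)-C\theta-4R/n,
\]
where $C$ depends only on $\|V\|_{C^2}$.
\end{Proposition}

\begin{proof}
Let $H=H_m(x)$, and let $H^0$ be obtained from $H$ by cutting $[0,m-1]$ into blocks of length $n$. Both matrices have the same derivative $B$. Define
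\[
Q=\sum_i\chi(E_i)E_i'\,\psi_i\psi_i^*
\]
from the eigenvectors of $H$, and define $Q^0$ in the same way in each block of $H^0$. Let $\mathfrak n_\sigma(X)$ be the number of singular values of $X$ that exceed $\sigma$. Then
\begin{equation}\label{count}
\E\,\mathfrak n_\sigma(Q)=mF_m(\sigma),\qquad\E\,\mathfrak n_\sigma(Q^0)=mF_n(\sigma).
\end{equation}
We shall show that $Q-Q^0$ is the sum of a matrix of small rank and one of small Hilbert--Schmidt norm.

\smallskip
\emph{Step 1: Express the slopes through resolvents.}
Put $\eta=\theta^2\delta$ and $z=E+\ii\eta$. Let $G=(H-z)^{-1}$, $G^0=(H^0-z)^{-1}$, and
\[
M=\frac\eta\pi\int\chi(E)\,GBG^*\,dE,\qquad M^0=\frac\eta\pi\int\chi(E)\,G^0BG^{0*}\,dE .
\]
In the eigenbasis of $H$, the entries of $M$ are $k(E_i,E_j)B_{ij}$, where
\[
k(a,b)=\frac\eta\pi\int\frac{\chi(E)\,dE}{(a-E-\ii\eta)(b-E+\ii\eta)}=\chi(a)\frac{2\ii\eta}{b-a+2\ii\eta}+O(\sqrt\eta).
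\]
The main term is the residue obtained on replacing $\chi(E)$ by $\chi(a)$. The error bound follows from Cauchy--Schwarz and $|\chi(E)-\chi(a)|\le\min\{1,|E-a|\}$.

On the diagonal the main term reproduces $Q$. Off the diagonal it vanishes unless $E_i\in I$. Its modulus is always at most $1$, and it is at most $2\eta/\delta$ when $|E_i-E_j|>\delta$. Since $\sum_{i,j}B_{ij}^2\le Cm$, Lemma \ref{pairs} gives
\begin{equation}\label{s1}
\E\|M-Q\|_\HS^2\le Cm\bigl(\eta+\eta^2/\delta^2+s(m,\delta)^{1/2}\bigr)\le Cm\theta^3 .
\end{equation}
The same argument in each block gives $\E\|M^0-Q^0\|_\HS^2\le Cm\theta^3$.

\smallskip
\emph{Step 2: Compare the resolvents away from the cuts.}
Let $\Pi$ be the coordinate projection that removes the first $R$ and the last $R$ sites of every block. By the resolvent identity,
\begin{equation}\label{T}
T:=\Pi(G^0-G)=\sum_{(a,a')}(\Pi G^0\be_a)(G^*\be_{a'})^* .
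\end{equation}
The sum runs over the ordered pairs of neighbouring sites in different blocks, so it has fewer than $2m/n$ terms.

Let $\Lambda_a$ consist of the $R$ sites of the block of $a$ that are nearest to $a$, including $a$ itself. Let $\hat a$ be the next site of that block. Cutting off $\Lambda_a$ and using \eqref{cramer}, we obtain
\[
\Pi G^0\be_a=\pm f_{\Lambda_a}(x,z)^{-1}\,\Pi G^0\be_{\hat a}.
\]
The zeros of $f_{\Lambda_a}(x,\cdot)$ are real, so $|f_{\Lambda_a}(x,z)|\ge|f_{\Lambda_a}(x,E)|$.

Write $T=T_1+T_2$, where $T_2$ collects the terms of \eqref{T} with $|f_{\Lambda_a}(x,E)|<1/w$. Let $r(x,E)$ be the number of these terms. By the barrier property, $\E\int_Ir\,dE\le2mw/n$. For any unit vector $u$,
\begin{equation}\label{plancherel}
\int\|Gu\|^2dE=\int\|G^*u\|^2dE=\pi/\eta,
\end{equation}
and the same holds for $G^0$. So the trace norm of $T_1$ satisfies
\[
\int_I\|T_1\|_1\,dE\le w\sum_{(a,a')}\int\|G^0\be_{\hat a}\|\,\|G^*\be_{a'}\|\,dE\le\frac{2\pi mw}{n\eta}.
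\]
Let $P$ be the orthogonal projection onto the range of $T_2$. Then $\rank P\le r$ and $(1-P)T=(1-P)T_1$. Since $\|T\|\le2/\eta$,
\[
\|T\|_\HS^2=\|PT\|_\HS^2+\|(1-P)T\|_\HS^2\le\frac{4r}{\eta^2}+\frac2\eta\|T_1\|_1 .
\]
Therefore
\begin{equation}\label{s2}
\eta\,\E\int_I\|T\|_\HS^2\,dE\le\frac{Cmw}{n\eta}\le Cm\theta^4 .
\end{equation}

\smallskip
\emph{Step 3: Count singular values.}
We have
\[
\Pi(M^0-M)\Pi=\frac\eta\pi\int\chi(E)\bigl(TBG^{0*}\Pi+\Pi GBT^*\bigr)\,dE .
\]
For a unit vector $u$, Cauchy--Schwarz and \eqref{plancherel} give
\[
\Bigl|\int\chi\,\langle u,\Pi GBT^*\be_j\rangle\,dE\Bigr|^2\le\frac\pi\eta\|B\|^2\int_I\|T^*\be_j\|^2\,dE .
\]
Take the supremum over $u$, sum over $j$, and treat the adjoint of the other term in the same way. With \eqref{s2} this yields $\E\|\Pi(M^0-M)\Pi\|_\HS^2\le Cm\theta^4$.

By Step 1, the matrix $X=\Pi(Q^0-Q)\Pi$ therefore satisfies $\E\|X\|_\HS^2\le Cm\theta^3$, and hence $\E\,\mathfrak n_\theta(X)\le Cm\theta$. The matrix $Q^0-Q-X$ has rank at most $2\rank(1-\Pi)=4Rm/n$. By the min--max principle,
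\[
\mathfrak n_{\sigma+\theta}(Q^0)\le\mathfrak n_\sigma(Q)+\mathfrak n_\theta(X)+4Rm/n .
\]
Integrating in $x$ and using \eqref{count} completes the proof.
\end{proof}

\section{Iteration for an arbitrary irrational frequency}

In this section $d=1$, $V$ is analytic and $\alpha$ is irrational.

\subsection{Long boxes have thin spectrum}

\begin{Lemma}\label{thin}
Let $0<t<1$, let $(R,t^2)$ be a barrier, and let $p/q$ be rational. If $n|\alpha-p/q|\le t^3$, then $s(n,t^3)\le CqR^3t$.
\end{Lemma}

\begin{proof}
We may assume that $Rt$ is smaller than a suitable constant, since $s(n,t^3)\le|I|+2$. Let $\mathcal X$ be the set of $(x,E)\in\T\times I$ such that, for some $y\in x+q^{-1}\Z$, one of the following holds:
\begin{itemize}
\item $\dist(E,\spec H_\Lambda(y))<t$ for some interval $\Lambda$ with $0\in\Lambda\subset[-R,R]$;
\item $|f_{[1,R]}(y,E)|<t^{-2}$ or $|f_{[-R,-1]}(y,E)|<t^{-2}$.
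\end{itemize}
Then $\mes\mathcal X\le CqR^3t$. We claim that $\dist(E,\spec H_n(x))>t^3$ whenever $E\in I$ and $(x,E)\notin\mathcal X$. This gives $s(n,t^3)\le\mes\mathcal X+2t^3$, as required.

Suppose instead that $H_n(x)$ has an eigenvector $u$ with eigenvalue within $t^3$ of $E$. Normalize it by $\max|u|=|u_j|=1$, and extend it by zero. Put
\[
y=x+jp/q,\qquad\Lambda=[-R,R]\cap[-j,n-1-j],\qquad v=(u_{j+k})_{k\in\Lambda}.
\]
Since $|x+j\alpha-y|\le t^3$, we have
\[
(H_\Lambda(y)-E)v=h-u_{j+R+1}\be_R-u_{j-R-1}\be_{-R},\qquad\|h\|\le C\sqrt R\,t^3 .
\]
A boundary term can be nonzero only if the corresponding point $\pm R$ belongs to $\Lambda$.

Now $\|G_\Lambda(y,E)\|\le1/t$. If $R\in\Lambda$, then \eqref{cramer} gives
\[
|G_\Lambda(0,R)|=|G_\Lambda(0,0)|/|f_{[1,R]}(y,E)|\le t,
\]
and the same bound holds at $-R$. Hence $1=|v_0|\le C\sqrt R\,t^2+2t<1$, a contradiction.
\end{proof}

\subsection{The iterative lemma}
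Apply Theorem \ref{BJ}(2) with $\epsilon=\gamma/2$, and then Lemma \ref{barrier}. We obtain an integer $C_0$ and $a>0$ such that $(R_k,t_k^6)$ is a barrier for all large $k$, where
\begin{equation}\label{par}
R_k=C_0q_k,\qquad t_k=e^{-aq_k}.
\end{equation}
Put $\theta_k=t_k^{1/12}$, and let $n_k$ be the largest power of two not exceeding $\max\{t_k^{-1},\,t_k^3q_{k+1}\}$. For large $k$ we have $t_{k+1}^{-1}\ge\max\{t_k^{-1},q_{k+1}\}$, so $n_{k+1}\ge n_k$.

\begin{Proposition}[Iterative Lemma]\label{iter}
Let $k$ be large and let $n$ be a power of two with $2R_k<n\le n_k$. Then for all $j\ge k$ and $\sigma>0$,
\[
F_{n_j}(\sigma)\ge F_n(\sigma+C\theta_k)-C\theta_k-4R_k/n .
\]
\end{Proposition}

\begin{proof}
All box lengths below are powers of two. We check \eqref{hyp}, with the barrier $(R_j,t_j^6)$ and with $\theta=\theta_j$, for two kinds of step. Note that $\theta_j^6=t_j^{1/2}$.

\smallskip
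\emph{Step A at level $j$: from $n$ to $m$, where $2R_j<n\le m\le n_j$.}
Take $\delta=t_j^3$, so that $w/(n\delta)\le t_j^3$. Let $N$ be either $n$ or $m$. If $N\le t_j^{-1}$, then $s(N,\delta)\le2t_j^2$. Otherwise $N\le t_j^3q_{j+1}$, so $N|\alpha-p_j/q_j|\le t_j^3$, and Lemma \ref{thin} gives $s(N,\delta)\le Cq_j^4t_j$. Thus \eqref{hyp} holds for large $j$.

\smallskip
\emph{Step B at level $j$: from $n_j$ to $m$, where $n_j\le m\le t_j^{-4}n_j$.}
Take $\delta=t_j/m$. Then $s(n_j,\delta)$ and $s(m,\delta)$ are at most $2t_j$, and $w/(n_j\delta)=t_j^5m/n_j\le t_j$. Again \eqref{hyp} holds. The boundary loss is $4R_j/n_j\le8R_jt_j\le\theta_j$.

\smallskip
Let $m_j$ be the largest power of two not exceeding $\min\{n_{j+1},t_j^{-4}n_j\}$. Step B leads from $n_j$ to $m_j$. If $m_j<n_{j+1}$, then
\[
m_j\ge\tfrac12t_j^{-4}n_j\ge\frac{q_{j+1}}{4t_j},\qquad\text{so}\qquad\frac{R_{j+1}}{m_j}\le4C_0t_j .
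\]
In that case Step A at level $j+1$ leads from $m_j$ to $n_{j+1}$. In both cases Proposition \ref{step} gives
\[
F_{n_{j+1}}(\sigma)\ge F_{n_j}(\sigma+2\theta_j)-C\theta_j .
\]
Finally, Step A at level $k$ leads from $n$ to $n_k$. The $q_j$ are increasing integers, so $\sum_{j\ge k}\theta_j\le C\theta_k$. The proposition follows.
\end{proof}

\subsection{Choice of the initial scale}
In the case $\beta(\alpha)>0$ below, we reduce the trace of a periodic approximant to a trigonometric polynomial of bounded degree, as in \cite{A0,JM}.

\begin{Lemma}\label{scales}
There is an infinite set $\mathcal Q\subset\{q_k\}$ such that, for all $\epsilon,A>0$, we have $\cD(q,\epsilon)\le q^{-A}$ for all large $q\in\mathcal Q$.
\end{Lemma}

\begin{proof}
\emph{Case a: $\beta(\alpha)=0$.} Let $C_0,c$ be the constants of Theorem \ref{BJ}(2) for the given $\epsilon$. For large $\ell$ choose $j$ with $C_0q_j\le\ell<C_0q_{j+1}$. Then $\log\ell=o(q_j)$, so $\cD(\ell,\epsilon)\le e^{-cq_j}\le\ell^{-A}$. Thus we can take $\mathcal Q=\{q_k\}$.

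\smallskip
\emph{Case b: $\beta(\alpha)>0$.} Fix $0<\beta_0<\beta(\alpha)$. Let $\mathcal Q$ consist of the denominators of the convergents with $|\alpha-p/q|\le e^{-\beta_0q}$. We may assume $\epsilon<\min\{\gamma,\beta_0/2\}$. All estimates that follow are uniform in $E\in I$.

Put $D(x)=\tr A_q^{p/q}(x,E)$. Telescoping the products and using \eqref{upper} with $\beta_0/4$ in place of $\epsilon$, we get for large $q$
\begin{equation}\label{tel}
|\tr A_q(x,E)-D(x)|\le Cq^2e^{-\beta_0q}e^{q(L(E)+\beta_0/4)}\le e^{q(L(E)-\epsilon)} .
\end{equation}
The spectral radius of $A_q^{p/q}(x,E)$ is at most $\max\{1,|D(x)|\}$, and the average of its logarithm is $qL(p/q,E)$. By Theorem \ref{BJ}(1), it follows that $\max|D|\ge e^{q(L(E)-\epsilon/8)}$ for large $q$.

The function $D$ is $1/q$-periodic, and it is bounded by $e^{Cq}$ on a fixed complex strip. Its Fourier coefficient at $kq$ is therefore at most $e^{Cq-cq|k|}$. So $|D(x)-P(qx)|\le1$ for a trigonometric polynomial $P$ of degree at most $k_0$, where $k_0$ does not depend on $q$ or $E$. By the Remez inequality,
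\[
\mes\{|P|\le e^{-\epsilon q/4}\max|P|\}\le Ce^{-\epsilon q/(8k_0)}.
\]
Hence $|D(x)|\ge e^{q(L(E)-\epsilon/2)}$ outside a set of this measure. For such $x$, \eqref{tel} gives
\[
\|A_q(x,E)\|\ge\tfrac12|\tr A_q(x,E)|\ge e^{q(L(E)-\epsilon)}.\qedhere
\]
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{main}}
Since $L$ is continuous, it suffices to show $\nu_{ac}(I)=\nu(I)$ for each compact interval $I\subset\{L>0\}$. Let $a$ be as in \eqref{par}, and then fix $\epsilon<\min\{a/60,\gamma/20\}$.

Let $\ell=q_k\in\mathcal Q$ be large, and let $n$ be the largest power of two not exceeding $q_k^2$. Then $2R_k<n\le n_k$. Put $\sigma=\frac12e^{-5\epsilon q_k}$. By Lemma \ref{scales} and Proposition \ref{initial},
\[
F_n(2\sigma)\ge\nu(I)-o(1)\qquad\text{as }k\to\infty.
\]
Since $\theta_k=e^{-aq_k/12}$ and $5\epsilon<a/12$, we have $C\theta_k\le\sigma$. Lemma \ref{criterion} and Proposition \ref{iter} now give
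\[
\nu_{ac}(I)\ge\limsup_{j\to\infty}F_{n_j}(\sigma)\ge F_n(2\sigma)-C\theta_k-C/q_k\ge\nu(I)-o(1).
\]
Letting $q_k\to\infty$ in $\mathcal Q$ completes the proof.\qed

\subsection{Proof of Corollary \ref{crit}}
The supercritical energies are covered by Theorem \ref{main}.

At a subcritical energy the cocycle is almost reducible \cite{A1,A2}. An almost reducible cocycle whose rotation number lies in a certain set of full Lebesgue measure is analytically conjugate to a cocycle of rotations \cite[Corollary 1.5]{A1}. The rotation number is an affine function of $\cN$, and $\cN$ pushes $\nu$ forward to Lebesgue measure. So at $\nu$-almost every subcritical energy the transfer matrices are bounded uniformly in $n$ and $x$. On the set of such energies all spectral measures are absolutely continuous \cite{S}, and hence so is $\nu$.

Finally, for Lebesgue-almost every $E$ with $L(E)=0$ the cocycle is analytically conjugate to a cocycle of rotations \cite{AFK}, so $E$ is not critical. Thus the critical energies form a Lebesgue null set, and $\nu$ is singular on it.\qed

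\subsection{Proof of Theorem \ref{multi}}
We prove a more general statement.

\begin{Proposition}\label{general}
Let $V$ be Gevrey on $\T^d$. If $L$ is continuous and positive on a compact interval $I$, and (LD) holds on $I$, then $\nu$ is absolutely continuous on $I$.
\end{Proposition}

\begin{proof}
By Lemma \ref{barrier} there is $c\in(0,1)$ such that $(R,e^{-R^c})$ is a barrier for all large $R$. For large $n$ apply Proposition \ref{step} with
\[
m=2n,\qquad R=\lfloor\sqrt n\rfloor,\qquad w=e^{-R^c},\qquad\delta=\sqrt w/n,\qquad\theta=\exp(-n^{c/3}).
\]
Every quantity on the left of \eqref{hyp} is at most $4\sqrt w\le\theta^6$. Iterating, we get for all $j\ge0$
\[
F_{2^jn}(\sigma)\ge F_n\bigl(\sigma+2\exp(-n^{c/3})\bigr)-Cn^{-1/2}.
\]
Now take $n$ and $\bv$ from Proposition \ref{initial}, with $\epsilon=\gamma/20$ and $b=6/c$, and put $\sigma=\frac12e^{-5\epsilon\ell}$. Since $n^{c/3}\ge\ell^2/2$, we have $2\exp(-n^{c/3})\le\sigma$ for large $\ell$. Lemma \ref{criterion} gives $\nu_{ac}(I)\ge\nu(I)-o(1)$ as $\ell\to\infty$.
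\end{proof}

Together with Theorem \ref{LD}, this proves part (1), and part (2) for $d=2$. For $d=1$, choose $\alpha_2$ such that $(\alpha,\alpha_2)$ is Diophantine; almost every $\alpha_2$ will do. Regarded as a function on $\T^2$, the potential $W$ is still Gevrey and nowhere flat, and the operators are unchanged. So the case $d=2$ applies.\qed

\subsection{Proof of Theorem \ref{Lp}}
Let $I_0$ be a compact interval in the interior of $I$. Divide it into $2^k$ half-open intervals $J$ of equal length $\delta$, and let $J^\pm$ be the two halves of $J$. We claim that
\begin{equation}\label{haar}
\sum_J|\nu(J^+)-\nu(J^-)|\le k^C\delta^\varrho\qquad\text{for large }k.
\end{equation}

\emph{Step 1: Approximate $\nu$ by an algebraic measure.}
Let $\tilde H(x)$ be the polynomial approximant \eqref{poly} for the box $\Lambda=[-\ell,\ell]$, and put
\[
\mu=\int_0^1\sum_i\tilde\psi_i(0)^2\,\delta_{\tilde E_i(x)}\,dx .
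\]
As in Proposition \ref{general}, $(\ell,w)$ is a barrier with $w=e^{-\ell^c}$.

Let $z=E+\ii\eta$ with $0<\eta<1$. By \eqref{cramer}, $|G_\Lambda(0,\ell)|\le\eta^{-1}|f_{[1,\ell]}(x,E)|^{-1}$, and similarly at $-\ell$. By the resolvent identity, the $(0,0)$ entries of $(H(x)-z)^{-1}$ and $G_\Lambda(x,z)$ therefore differ by at most $2w\eta^{-2}$ outside a set of $(x,E)$ of measure $2w$. They always differ by at most $2/\eta$. Taking imaginary parts and using \eqref{poly}, we get
\[
\int_I|(\nu-\mu)*P_\eta|\,dE\le Cw\eta^{-2},
\]
where $P_\eta$ is the Poisson kernel.

Convolution with $P_\eta$ moves all but $C\sqrt\eta$ of the mass of a probability measure by less than $\sqrt\eta$. Since $\cN$ is H\"older continuous, it follows that for small $\eta$ and every interval $K\subset I_0$,
\[
|\nu(K)-\mu(K)|\le C\eta^{\varrho/2}+Cw\eta^{-2}.
\]
Choose $\eta=\delta^{6/\varrho}$ and $\ell=\lceil k^{2/c}\rceil$. Then
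\begin{equation}\label{approx}
|\nu(K)-\mu(K)|\le C\delta^3 .
\end{equation}

\emph{Step 2: Split $\mu$ into monotone pieces.}
The real curve $\{p=0\}$ is the disjoint union of the analytic graphs of the $\tilde E_i$. On it we have $\tilde E_i'=-\partial_xp/\partial_Ep$ and $\tilde\psi_i(0)^2=\tilde f_{[-\ell,-1]}\tilde f_{[1,\ell]}/\partial_Ep$. Thus $\tilde E_i'$, and also the derivative of $\tilde\psi_i(0)^2/\tilde E_i'$ when $\tilde E_i$ is nonconstant, are restrictions of two fixed rational functions of degree at most $\ell^C$.

On each graph the numerators of these functions either vanish identically or have isolated zeros. By Section \ref{sa} there are at most $\ell^C$ isolated zeros in all. Cut the graphs at these points. This writes $\mu$ as a sum of at most $\ell^C$ positive measures $\mu_r$. Each $\mu_r$ is either a point mass or is carried by an interval on which its density is monotone.

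For such a measure, the masses of consecutive half-intervals form a monotone sequence along the support, apart from at most two terms at its ends. Hence, by \eqref{approx},
\[
\sum_J|\mu_r(J^+)-\mu_r(J^-)|\le C\max_J\mu_r(J)\le C\max_J\mu(J)\le C\delta^\varrho .
\]
Summing over $r$ and using \eqref{approx} again proves \eqref{haar}.

\smallskip
\emph{Step 3: Interpolate.}
Let $\rho_k$ be the function equal to $\nu(J)/\delta$ on each $J$. By \eqref{haar} and H\"older continuity,
\[
\|\rho_{k+1}-\rho_k\|_{L^1}\le k^C\delta^\varrho,\qquad\|\rho_{k+1}-\rho_k\|_{L^\infty}\le C\delta^{\varrho-1}.
\]
Therefore $\|\rho_{k+1}-\rho_k\|_{L^p}^p\le C^pk^C\delta^{1-p(1-\varrho)}$, with $\delta=2^{-k}|I_0|$. If $p<1/(1-\varrho)$, the sequence $\rho_k$ converges in $L^p(I_0)$. Since $\rho_k\,dE$ converges weakly to $\nu|_{I_0}$, the limit is the density of $\nu$.\qed

\begin{thebibliography}{99}

\bibitem{A0} A. Avila, \textit{Global theory of one-frequency Schr\"odinger operators.} Acta Math. \textbf{215} (2015), 1--54.

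\bibitem{A1} A. Avila, \textit{Almost reducibility and absolute continuity I.} arXiv:1006.0704.

\bibitem{A2} A. Avila, \textit{KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schr\"odinger operators.} arXiv:2307.11071.

\bibitem{AD} A. Avila; D. Damanik, \textit{Absolute continuity of the integrated density of states for the almost Mathieu operator with non-critical coupling.} Invent. Math. \textbf{172} (2008), 439--453.

\bibitem{AFK} A. Avila; B. Fayad; R. Krikorian, \textit{A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies.} Geom. Funct. Anal. \textbf{21} (2011), 1001--1019.

\bibitem{ALSZ} A. Avila; Y. Last; M. Shamis; Q. Zhou, \textit{On the abominable properties of the almost Mathieu operator with well approximated frequencies.} arXiv:2110.07974.

\bibitem{BPR} S. Basu; R. Pollack; M.-F. Roy, \textit{Algorithms in Real Algebraic Geometry.} 2nd ed., Springer (2006).

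\bibitem{BH} N. Bouleau; F. Hirsch, \textit{Dirichlet Forms and Analysis on Wiener Space.} de Gruyter (1991).

\bibitem{B1} J. Bourgain, \textit{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications.} Ann. of Math. Stud. \textbf{158}, Princeton (2005).

\bibitem{B2} J. Bourgain, \textit{Positivity and continuity of the Lyapounov exponent for shifts on $\T^d$ with arbitrary frequency vector and real analytic potential.} J. Anal. Math. \textbf{96} (2005), 313--355.

\bibitem{BG} J. Bourgain; M. Goldstein, \textit{On nonperturbative localization with quasi-periodic potential.} Ann. of Math. \textbf{152} (2000), 835--879.

\bibitem{BJ} J. Bourgain; S. Jitomirskaya, \textit{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential.} J. Stat. Phys. \textbf{108} (2002), 1203--1218.

\bibitem{Eli} L. H. Eliasson, \textit{Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum.} Acta Math. \textbf{179} (1997), 153--196.

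\bibitem{F} A. Furman, \textit{On the multiplicative ergodic theorem for uniquely ergodic systems.} Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997), 797--815.

\bibitem{GJ1} L. Ge; S. Jitomirskaya, \textit{Intrinsic symplectic structure and sharp arithmetic universality.} arXiv:2407.08866.

\bibitem{GJ2} L. Ge; S. Jitomirskaya, \textit{Supercritical Anderson localization for Diophantine frequencies.} arXiv:2612.25132.

\bibitem{GJZ} L. Ge; S. Jitomirskaya; X. Zhao, \textit{Stability of the non-critical spectral properties I: arithmetic absolute continuity of the integrated density of states.} arXiv:2204.11000.

\bibitem{GS1} M. Goldstein; W. Schlag, \textit{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions.} Ann. of Math. \textbf{154} (2001), 155--203.

\bibitem{GS2} M. Goldstein; W. Schlag, \textit{Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues.} Geom. Funct. Anal. \textbf{18} (2008), 755--869.

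\bibitem{HS} R. Han; W. Schlag, \textit{H\"older continuity of the integrated density of states for quasi-periodic Jacobi block matrices.} arXiv:2511.07607.

\bibitem{HSY} R. Han; W. Schlag; F. Yang, \textit{Cantor spectrum at a fixed Diophantine frequency.} arXiv:2611.31904.

\bibitem{JM} S. Jitomirskaya; C. A. Marx, \textit{Analytic quasi-periodic Schr\"odinger operators and rational frequency approximants.} arXiv:1201.4199.

\bibitem{K} S. Klein, \textit{Localization for quasiperiodic Schr\"odinger operators with multivariable Gevrey potential functions.} J. Spectr. Theory \textbf{4} (2014), 431--484.

\bibitem{LWYZ} X. Li; Z. Wang; J. You; Q. Zhou, \textit{Transfer operators, canonical center dynamics, and spectral applications for long-range operators.} arXiv:2606.29154.

\bibitem{MY} S. Marmi; J.-C. Yoccoz, \textit{Some open problems related to small divisors.} In: Dynamical Systems and Small Divisors, Springer (2002), 175--191.

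\bibitem{S} B. Simon, \textit{Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators.} Proc. Amer. Math. Soc. \textbf{124} (1996), 3361--3369.

\bibitem{SS} E. Sorets; T. Spencer, \textit{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials.} Comm. Math. Phys. \textbf{142} (1991), 543--566.

\bibitem{WXYZ} J. Wang; X. Xu; J. You; Q. Zhou, \textit{Absolute continuity of the integrated density of states in the localized regime.} arXiv:2305.00457.

\bibitem{YY} J. Ye; J. You, \textit{Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states.} arXiv:2611.15014.

\bibitem{Y} Y. Yomdin, \textit{The geometry of critical and near-critical values of differentiable mappings.} Math. Ann. \textbf{264} (1983), 495--515.

\end{thebibliography}
\end{document}
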